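# Shortest Paths through Weighted Regions by Digitization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weighted region problem asks for a cheapest path through a polyhedral subdivision in which every cell has its own cost per unit length. Polynomial-time approximation schemes for the plane have existed since 1991. In three dimensions, the known schemes run in polynomial time only under assumptions on the shapes of the cells. We give a $(1+\varepsilon)$-approximation for $n$ arbitrary convex cells in $\mathbb R^d$, for every fixed $d$, that uses $(n/\varepsilon)^{O(1)}$ arithmetic operations. This bound involves neither the coordinates nor the weights, which to our knowledge is new even in the plane. We digitize space with long and thin pixels, inside which a path can be shifted at almost no cost. The pixels are refined only near critical scales that are identified in advance. We also prove that some nearly optimal path has only $(n/\varepsilon)^{O(1)}$ bends.

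## 1 Introduction

**Context and motivation.** A vehicle crossing mixed terrain and a seismic wave crossing layers of rock move at different speeds in different places. The standard model subdivides space into convex cells and gives each cell a *weight*. A curve pays that weight for every unit of length it spends in the cell. Finding a cheapest curve between two points is the *weighted region problem* of Mitchell and Papadimitriou [14].

Exact solutions are out of reach. In the plane, the optimum cannot in general be expressed by radicals [9]. In $\mathbb R^3$, the problem is NP-hard already when all passable cells have the same weight [3]. One therefore asks for a path whose cost is within a factor $1+\varepsilon$ of the optimum.

The usual approach places sample points on the cell boundaries and snaps the bends of a path to them. Thin cells of large weight defeat this approach. A path may cross such a cell almost anywhere, but the points where it enters and leaves have to match very precisely. A sample that resolves all these crossings can be exponentially large in the bit length of the input.

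**Problem statement and prior work.** We ask whether the weighted region problem in three and more dimensions has a fully polynomial approximation scheme. We also ask whether the number of operations can be bounded in terms of $n$ and $\varepsilon$ alone.

For the plane, Mitchell and Papadimitriou [14] obtained time $O(n^8\log(nXW/\varepsilon))$ for integer coordinates up to $X$ and integer weights up to $W$. Schemes based on sample points are much faster in $n$, but depend on the angles of the cells [2, 17]. Cheng, Na, Vigneron and Wang [6] removed the dependence on the geometry, with a running time polynomial in the ratio $\rho$ of the extreme weights. Cheng, Jin and Vigneron [5] reduced the dependence on $\rho$ to a power of $\log\rho$.

In $\mathbb R^3$, the unweighted problem has had approximation schemes since the work of Papadimitriou [16] and Clarkson [8]. For weighted tetrahedra, Aleksandrov, Djidjev, Maheshwari and Sack [1] gave a scheme whose running time depends on the aspect ratios. The strongest result we know of is due to Cheng, Chiu, Jin and Vigneron [4]. Their running time is polynomial in $n$, $1/\varepsilon$ and $\log(XW)$, provided that every connected group of skinny tetrahedra has at most $c\log\log n+O(1)$ members, for a certain constant $c>0$. To our knowledge, the general case has remained open.

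**Our contribution.** We answer both questions positively. For every fixed $d$, we compute a $(1+\varepsilon)$-approximate path through $n$ weighted convex polytopes in $\mathbb R^d$ with
$$(n/\varepsilon)^{O(1)}$$
arithmetic operations and comparisons (Theorem 4.5). On rational input, the algorithm runs in polynomial time on a Turing machine. Obstacles, zero weights and cells of lower dimension are allowed, so weighted polyhedral surfaces are covered too. The exponent depends on $d$ and is large.

Our strategy comes from the digitization technique of Choudhary, Kerber and Raghvendra [7] for Čech filtrations. They replace a union of balls by pixels whose size follows the scale. To get a bound independent of the spread, they determine beforehand the scales at which something can change, and they resample only there. We carry out both steps for a metric problem, which requires three new ingredients.

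- Our pixels are not cubes, and they may be very long. They are small in a different sense: a path that starts at one point of a pixel can be deformed to start at any other, with little change in cost (Lemma 4.1).
- In the plane, an optimal path has $O(n^2)$ bends [14], but the proof uses planarity. We show in every fixed dimension that some nearly optimal path has polynomially many bends (Theorem 4.2).
- We show that the optimal cost is close to one of polynomially many explicit numbers (Lemma 4.3).

Several tools are borrowed. Sampling in geometric progression goes back to [16]. Our deformation is built one coordinate at a time, along well-chosen directions. It is an elementary, piecewise linear relative of constructions for Lipschitz stratifications and triangulations by Mostowski [15] and Valette [18]. We choose thresholds by averaging, as in the shifting technique [12].

**Outline.** Section 2 fixes the notation. Section 3 constructs the deformation and a first digitization, whose size depends on the spread. Section 4 removes this dependence and gives the algorithm. Section 5 lists open questions. The proofs for Section 2 are in the appendix.

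## 2 Preliminaries

The dimension $d$ is fixed, and all constants in $O(\cdot)$ may depend on it. We write $\|\cdot\|$ for the Euclidean norm.

**Cells and paths.** The input consists of two points $s,t\in\mathbb R^d$, compact convex polytopes $C_1,\dots,C_n$, and weights $0\le w_1\le\dots\le w_n$, where $n\ge2$. We call the polytopes *cells*. Each is given by at most $n$ linear inequalities, and cells may overlap. The weight of a point is the least weight of a cell containing it. Points in no cell are forbidden. The cost of a rectifiable curve is the integral of the weight with respect to arc length.

A *path* $P$ is a sequence of points $y_0,\dots,y_m$ together with indices $i_1,\dots,i_m$ such that $y_{j-1},y_j\in C_{i_j}$. Its $j$-th *link* is the segment $y_{j-1}y_j$, which has *index* $i_j$ and weight $w(j):=w_{i_j}$. We set
$$\operatorname{cost}(P):=\sum_{j=1}^m w(j)\,\|y_j-y_{j-1}\|.$$
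The polygonal curve traced by $P$ costs at most this much. A path is *reduced* if between any two links of the same index there is a link of smaller index.

**Lemma 2.1.** *Every curve can be replaced by a path with the same endpoints and no larger cost. Every path can be made reduced without increasing its cost or its number of links. A reduced path has fewer than $2^n$ links.*

Let $\mathrm{OPT}$ be the infimal cost of a curve from $s$ to $t$. If it is finite, then by compactness it is attained by a reduced path. The cases $\mathrm{OPT}=\infty$ and $\mathrm{OPT}=0$ are solved by a search in the intersection graph of all cells, respectively of the cells of weight zero. We assume $0<\mathrm{OPT}<\infty$ from now on.

**Homogeneous coordinates.** We add a coordinate $x_0$ and identify $\mathbb R^d$ with the hyperplane $x_0=1$ in $\mathbb R^{d+1}$. Affine functions then become linear forms. A *slice* is a hyperplane $x_0=\lambda$ with $\lambda>0$. A path in this slice is defined as above, with the cells $\lambda C_i$. Slices other than $x_0=1$ are needed only for Lemma 4.3.

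**Elimination.** The *input forms* are the functions in the inequalities of the cells, together with the $2d$ functions $x_i-s_i$ and $x_i-t_i$ in the original coordinates. We close this family under Fourier–Motzkin elimination, in coordinates in which no hyperplane is too steep.

**Lemma 2.2.** *With $n^{O(1)}$ operations, one can compute linear coordinates $x_1,\dots,x_d$ on $\mathbb R^d$ and sets $\mathcal H_0=\{x_0\},\mathcal H_1,\dots,\mathcal H_d$ of linear forms with the following properties.*

1. *Every $h\in\mathcal H_\ell$ has the shape $h=x_\ell-g_h(x_0,\dots,x_{\ell-1})$.*
2. *Every non-constant input form is a non-zero multiple of a form in $\mathcal H_d$.*
3. *For distinct $h,h'\in\mathcal H_\ell$, we have $h-h'=\pm\theta f$ with $\theta>0$ and $f\in\mathcal H_{\ell'}$ for some $\ell'<\ell$.*
4. *The sizes of the sets, the coefficients of $x_1,\dots,x_d$ in all forms, and the entries of the coordinate change and its inverse are at most $n^{O(1)}$ in absolute value.*

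Let $\mathcal H$ be the union of these sets. We call the numbers $\theta$ in property 3 *multipliers*. They may be arbitrarily small. A *word* $\alpha$ is a sequence of at most $d$ multipliers. We write $|\alpha|$ for its length and $\Theta_\alpha$ for its product, which is $1$ for the empty word.

We fix an integer $N=n^{O(1)}$, $N\ge4^{d+2}$, that bounds each of the following:

- $|\mathcal H|$ and the number of words;
- the sum of the absolute coefficients of $x_1,\dots,x_{\ell-1}$ in each $g_h$;
- the Lipschitz constant of each $h\in\mathcal H$ on each slice;
- the ratio $\|u\|/\|u\|_\infty$ for non-zero $u\in\mathbb R^d$, with the maximum norm taken in the new coordinates.

Two points *have the same signs* if every form in $\mathcal H$ has the same sign ($-$, $0$ or $+$) at both. By property 2, such points lie in the same cells of their respective slices. Moreover, if one of them is a multiple of $t$, then so is the other.

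**Arrangements.** An arrangement of $H$ hyperplanes partitions $\mathbb R^d$ into $O(H^d)$ relatively open convex faces, which can be listed with $H^{O(1)}$ operations [10]. We can also find the point nearest to a given point in the closure of a face. To do so, we project onto all intersections of at most $d$ hyperplanes and keep the nearest feasible projection.

## 3 A first digitization scheme

In this section, we move one point and drag the rest of space along, in such a way that no point leaves its cells.

### 3.1 Dragging the space

We prescribe how much each form may change in terms of its current value. A *tolerance* is a family of non-decreasing functions $\omega_0,\dots,\omega_d:[0,\infty)\to[0,\infty)$ such that

- **(T1)** $\omega_\ell(r)\le r/2$ for all $\ell$ and $r$;
- **(T2)** $\theta\,\omega_{\ell'}(r)\le\omega_\ell(r_1)+\omega_\ell(r_2)$ whenever $\ell'<\ell$, $\theta$ is a multiplier, and $\theta r\le r_1+r_2$.

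These functions need not be continuous.

**Lemma 3.1 (Dragging lemma).** *Let $(\omega_\ell)$ be a tolerance. Let $x,x'$ be points with positive $0$-th coordinates such that*
$$|h(x')-h(x)|\le\omega_\ell(|h(x)|)\qquad\text{for all }\ell\text{ and all }h\in\mathcal H_\ell .$$
*Then there is a map $v$ from the slice of $x$ to $\mathbb R^{d+1}$ such that*

1. *$v(x)=x'-x$, and the coordinate $v_0$ is constant;*
2. *$y$ and $y+v(y)$ have the same signs for every $y$;*
3. *$\|v(y)-v(y')\|\le N^{d+1}E(y,y')$ for all $y,y'$, where*
$$E(y,y'):=\max_{\ell,\ h\in\mathcal H_\ell}\bigl|\,\omega_\ell(|h(y)|)-\omega_\ell(|h(y')|)\,\bigr| .$$

*Proof.* We define $v_0(y),\dots,v_d(y)$ in this order, ensuring that
$$|h(v(y))|\le\omega_\ell(|h(y)|)\qquad\text{for all }h\in\mathcal H_\ell. \tag{1}$$
Suppose that the coordinates below $\ell$ have been defined. For a single $h\in\mathcal H_\ell$, condition (1) confines $v_\ell(y)$ to the closed interval with center $g_h(v(y))$ and radius $\omega_\ell(|h(y)|)$.

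Any two of these intervals meet. Indeed, write $h-h'=\pm\theta f$ with $f\in\mathcal H_{\ell'}$ and $\ell'<\ell$. Then $\theta|f(y)|\le|h(y)|+|h'(y)|$. By induction and (T2), the distance between the two centers is
$$\theta\,|f(v(y))|\le\theta\,\omega_{\ell'}(|f(y)|)\le\omega_\ell(|h(y)|)+\omega_\ell(|h'(y)|).$$
Hence the intersection $J_\ell(y)$ of all the intervals is non-empty. We let $v_\ell(y)$ be the point of $J_\ell(y)$ nearest to $(x'-x)_\ell$.

For the first claim, suppose that $v(x)$ agrees with $x'-x$ in the coordinates below $\ell$. The hypothesis then says that $(x'-x)_\ell\in J_\ell(x)$, so they also agree in coordinate $\ell$. The interval $J_0(y)$ depends only on the slice, so $v_0$ is constant. The second claim follows from (1) and (T1).

For the third claim, put $e_\ell:=\max_{\ell'\le\ell}|v_{\ell'}(y)-v_{\ell'}(y')|$, so that $e_0=0$. When $y$ is replaced by $y'$, each center moves by at most $Ne_{\ell-1}$ and each radius changes by at most $E(y,y')$. So the endpoints of $J_\ell$, and with them $v_\ell$, move by at most $Ne_{\ell-1}+E(y,y')$. This gives $e_d\le N^dE(y,y')$. Passing to the Euclidean norm costs another factor $N$. ∎

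### 3.2 Eager pixels

Fix $\delta\in(0,\frac12]$. An *eager pixel* is a maximal subset of $\mathbb R^d$ on which each $h\in\mathcal H$ has constant sign and, if it is non-zero, a constant value of $\lfloor\log_{1+\delta}|h|\rfloor$. Such a pixel is thin across the hyperplanes that are close to it, but it can be very long in other directions.

**Theorem 3.2.** *Let $x,x'$ lie in the same eager pixel. For every path $P$ from $x$ to $t$, there is a path from $x'$ to $t$ with the same indices and cost at most $(1+N^{d+2}\delta)\operatorname{cost}(P)$.*

*Proof.* The functions $\omega_\ell(r)=\delta r$ form a tolerance, and $x,x'$ satisfy the hypothesis of Lemma 3.1. We have $E(y,y')\le\delta N\|y-y'\|$. Thus the map $y\mapsto y+v(y)$ preserves all cells, fixes $t$, and stretches distances by a factor of at most $1+N^{d+2}\delta$. We apply it to the vertices of $P$. ∎

The weights play no role in this bound. However, there are infinitely many eager pixels. Even if we cut off the very small and very large values of the forms, their number grows with the logarithm of the ratio between the two cut-offs. This ratio plays the role of the spread in [7].

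## 4 Independence of the spread

### 4.1 Overview of the construction

Suppose that we are interested in paths of cost about $L$. Links of weight $w$ then have total length at most about $L/w$. If a distance $r$ is much larger than $L/w$, these links are too short to notice it. If $r$ is much smaller than $L/w$, they can absorb a displacement of size $r$ almost for free. So the exact value of $r$ matters only when it is comparable to $L/w$ for some weight $w$.

Elimination rescales distances by multipliers, so the critical scales are the numbers $L/(w\Theta_\alpha)$. There are only polynomially many of them. We sample finely near these scales and not at all in between.

The values of a form on one pixel may now differ by an arbitrary factor, so the linear tolerance of Theorem 3.2 no longer works. We replace it by step functions whose jumps avoid the heavy links of the path at hand.

### 4.2 Lazy pixels

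Fix a *cost scale* $L>0$ and an *accuracy* $\kappa\in(0,\frac12]$. Set
$$K:=N^{d+6},\qquad \delta:=\frac{\kappa}{2K},\qquad \Gamma:=\frac{2^{n+1}K}{\kappa},$$
and let $I$ be the least integer with $(1+\delta)^I\ge\Gamma$. The *breakpoints* are $0$ and the numbers
$$\pm(1+\delta)^i\,\frac{L}{w\,\Theta_\alpha},$$
where $|i|\le I$, $w$ is a positive weight, and $\alpha$ is a word. A *bucket* is either a single breakpoint or a maximal open interval without breakpoints.

A *pixel* is a maximal subset of $\mathbb R^d$ on which every $h\in\mathcal H$ stays in one bucket. The pixels are the faces of a hyperplane arrangement. Since $I=O(\delta^{-1}\log\Gamma)$, their number is at most an explicit quantity
$$Z(\kappa)=(n/\kappa)^{O(1)}$$
that does not depend on $L$. All points of a pixel have the same signs, so every cell is a union of pixels.

Consider an open bucket whose absolute values form the interval $(a,b)$, with $0\le a<b\le\infty$. We call it *narrow* if $b\le(1+\delta)a$, and *wide* otherwise. A wide bucket misses all the ranges that we sampled. Hence, for a wide bucket and a word $\alpha$, every weight $w$ is of one of two kinds:
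$$\text{light:}\quad w\le\frac{L}{\Gamma\,\Theta_\alpha\,b},\qquad\qquad\text{heavy:}\quad w\ge\frac{\Gamma L}{\Theta_\alpha\,a}. \tag{2}$$
If $b=\infty$, only the weight $0$ is light. If $a=0$, no weight is heavy.

**Lemma 4.1 (Transport lemma).** *Let $x,x'$ be points with positive $0$-th coordinates such that $h(x)$ and $h(x')$ lie in the same bucket for every $h\in\mathcal H$. Let $P=(y_0,\dots,y_m)$ be a path in the slice of $x$, with $y_0=x$, $m\le2^n$ and $\operatorname{cost}(P)\le4L$.*

*Then there are vectors $u_0,\dots,u_m$ such that $y_0+u_0=x'$, each $y_j+u_j$ lies in the slice of $x'$ and has the same signs as $y_j$, and*
$$\sum_{j=1}^m w(j)\,\|u_j-u_{j-1}\|\ \le\ \kappa\bigl(\operatorname{cost}(P)+m2^{-n}L\bigr). \tag{3}$$

In particular, the points $y_j+u_j$ form a path with the same indices as $P$. Its cost exceeds that of $P$ by at most the right-hand side of (3). We call the left-hand side the *variation* of the displacement.

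*Proof.* Call a form $f\in\mathcal H$ *moving* if $f(x)\ne f(x')$. Along the segment $xx'$, a moving form stays in an open bucket, whose absolute values form an interval $(a_f,b_f)$. We cut the segment into finitely many steps. For a step from $z$ to $z'$, put
$$r_f:=|f(z)|,\qquad\Delta_f:=|f(z')-f(z)|.$$
Each moving form is bounded away from zero on the segment. So we can make the steps short enough that always $\Delta_f\le r_f/(2N^3)$. Over all steps, the numbers $\Delta_f$ add up to at most $b_f-a_f$.

We carry the path along step by step. Consider one step, and assume that the current path starts at $z$ and has cost $c\le8L$.

*Choosing thresholds.* A link $yy'$ *straddles* a number $\tau>0$ if, for some $h\in\mathcal H$, exactly one of $|h(y)|$ and $|h(y')|$ is at least $\tau$. The numbers straddled by a link form a set of measure at most $N^2\|y-y'\|$. Let $W(\tau)$ be the sum of the weights of the links that straddle $\tau$. Then $\int_0^\infty W(\tau)\,d\tau\le N^2c$.

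For every moving form $f$ and every word $\alpha$, we choose a threshold
$$\tau_{f,\alpha}\in[\rho/2,\rho],\qquad\text{where }\rho:=4^{-|\alpha|}\,\Theta_\alpha\, r_f .$$
If the bucket of $f$ is narrow, averaging gives a threshold with $W(\tau_{f,\alpha})\le2N^2c/\rho$. Since $2\cdot4^d\le N$ and $r_f>a_f$, we get
$$\Theta_\alpha\Delta_f\,W(\tau_{f,\alpha})\le N^3c\,\frac{\Delta_f}{a_f}. \tag{4}$$
If the bucket is wide, then by (2) the heavy links have total length at most $8\Theta_\alpha r_f/\Gamma$. They straddle a set of measure at most $8N^2\Theta_\alpha r_f/\Gamma$. This is less than $\rho/2$, because $\Gamma>16\cdot4^dN^2$. So we can choose a threshold that only light links straddle, and then
$$\Theta_\alpha\Delta_f\,W(\tau_{f,\alpha})\le\frac{mL}{\Gamma}\cdot\frac{\Delta_f}{b_f}. \tag{5}$$
For $b_f=\infty$, both sides of (5) are zero.

*The tolerance.* We define
$$\omega_\ell(r):=\sum_{f\text{ moving}}\ \sum_{|\alpha|\le\ell}\Theta_\alpha\Delta_f\cdot\mathbf 1[\,r\ge\tau_{f,\alpha}\,].$$
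There are at most $N^2$ terms. Each is at most $\Theta_\alpha\Delta_f\,r/\tau_{f,\alpha}\le Nr\Delta_f/r_f\le r/(2N^2)$. This proves (T1).

For (T2), let $\ell'<\ell$ and $\theta r\le r_1+r_2$. Suppose that the term $(f,\alpha)$ contributes to $\omega_{\ell'}(r)$, and let $\alpha\theta$ be the word $\alpha$ with $\theta$ appended. Then
$$\max(r_1,r_2)\ \ge\ \frac{\theta\,\tau_{f,\alpha}}{2}\ \ge\ 4^{-|\alpha|-1}\,\Theta_{\alpha\theta}\,r_f\ \ge\ \tau_{f,\alpha\theta}.$$
So the term $(f,\alpha\theta)$, which is $\theta$ times as large, contributes to $\omega_\ell(\max(r_1,r_2))$. This proves (T2).

The empty word shows that $\omega_\ell(r_f)\ge\Delta_f$ for every moving $f$ and every $\ell$. Hence Lemma 3.1 applies to $z$ and $z'$, and we displace every vertex $y$ of the current path by $v(y)$. For a link $yy'$, the quantity $E(y,y')$ is at most the sum of $\Theta_\alpha\Delta_f$ over the thresholds $\tau_{f,\alpha}$ that the link straddles. The variation in this step is therefore at most
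$$N^{d+1}\sum_{f,\alpha}\Theta_\alpha\Delta_f\,W(\tau_{f,\alpha}). \tag{6}$$

*Summing over the steps.* Let $V_k$ be the sum of the variations in the first $k$ steps. Every path obtained up to that point has cost at most $\operatorname{cost}(P)+V_k$. Over all steps, the ratios $\Delta_f/a_f$ in (4) add up to at most $\delta$, and the ratios $\Delta_f/b_f$ in (5) add up to at most $1$. So if the assumption $c\le8L$ held in the first $k$ steps, then (4)–(6) give
$$V_k\le K\Bigl(\delta\,\bigl(\operatorname{cost}(P)+V_k\bigr)+\frac{mL}{\Gamma}\Bigr)=\frac\kappa2\Bigl(\operatorname{cost}(P)+V_k+m2^{-n}L\Bigr).$$
It follows that $V_k\le\kappa(\operatorname{cost}(P)+m2^{-n}L)\le\frac52L$. The assumption $c\le8L$ therefore holds in the next step as well, and by induction in all steps.

Let $u_j$ be the total displacement of $y_j$. The triangle inequality gives (3), and the remaining claims are preserved by every step. ∎

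The number of steps in this proof may depend on the spread. This does no harm, since the algorithm never performs them.

### 4.3 Paths with few links

A path with very many links must return to pixels that it has visited before. We would like to cut out these loops. Each cut causes a small error, so we make many cuts at once, in disjoint parts of the path.

**Theorem 4.2.** *For every $\varepsilon\in(0,1]$, there is a path from $s$ to $t$ of cost at most $(1+\varepsilon)\mathrm{OPT}$ with at most*
$$M:=\min\Bigl\{2^n,\ 2Z\Bigl(\frac{\varepsilon}{16n^2}\Bigr)\Bigr\}=(n/\varepsilon)^{O(1)}$$
*links.*

*Proof.* We use the pixels for $L=\mathrm{OPT}$ and $\kappa=\varepsilon/(16n^2)$, and write $Z=Z(\kappa)$. Let $P=(y_0,\dots,y_m)$ be a reduced path from $s$ to $t$ with $\operatorname{cost}(P)\le2L$ and $m>2Z$. We claim that there is a reduced path from $s$ to $t$ with at most $(1-\frac1{2n})m$ links and cost at most $(1+4\kappa)\operatorname{cost}(P)$.

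*Finding loops.* Start with $a=0$, and let $y_b$ be the last vertex in the pixel of $y_a$. If $b>a$, we call the part from $y_a$ to $y_b$ a *loop*. If $b<m$, we continue with $a=b+1$. Every new starting vertex lies in a new pixel, so fewer than $Z$ links are outside the loops.

The *type* of a loop is the least index of its links. For some $i$, the loops of type $i$ contain more than $m/(2n)$ links in total. We remove these loops.

A *run* is a maximal sequence of consecutive links of index at least $i$. Each loop of type $i$ lies in a run and contains a link of index $i$. Since $P$ is reduced, a run has at most one such link, and so it contains at most one loop of type $i$.

*Removing one loop.* Let the loop go from $y_a$ to $y_b$, and let its run end at $y_e$. We call the part $Q$ from $y_b$ to $y_e$ the *tail*. It may have no links. We apply Lemma 4.1 to $Q$ with $x=y_b$ and $x'=y_a$. This gives displacements $u_b,\dots,u_e$ with $u_b=y_a-y_b$ and with variation
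$$V\le\kappa\bigl(\operatorname{cost}(Q)+(e-b)2^{-n}L\bigr).$$
We replace the loop and the tail by the displaced tail. This saves the cost of the loop and adds at most $V$.

If $e=m$, the displaced tail still ends at $t$. Otherwise, the next link has an index $i'<i$. Its cell contains $y_e+u_e$, so we can let the link start there. The weight $w_{i'}$ is at most every weight in the loop and in the tail. Hence the cost of this link grows by at most
$$w_{i'}\|u_e\|\ \le\ w_{i'}\|y_a-y_b\|+\sum_{j=b+1}^{e}w(j)\|u_j-u_{j-1}\|\ \le\ \operatorname{cost}(\text{loop})+V.$$
Altogether, the cost of the path grows by at most $2V$.

*Removing all loops of type $i$.* Different loops lie in different runs, and the first vertex of a run is never moved. So the removals do not interfere with each other. The tails are disjoint and $m<2^n$, so the total increase is at most
$$2\kappa\bigl(\operatorname{cost}(P)+L\bigr)\le4\kappa\operatorname{cost}(P).$$
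Reducing the resulting path by Lemma 2.1 proves the claim.

Now start with an optimal reduced path, and apply the claim as long as there are more than $2Z$ links. Since $2^n(1-\frac1{2n})^{2n^2}<1$, this takes at most $2n^2$ rounds. Throughout, the cost is at most $(1+4\kappa)^{2n^2}L\le\exp(\varepsilon/2)L\le(1+\varepsilon)L$. In particular it stays at most $2L$, as the claim requires. ∎

### 4.4 Finding the cost scale

The pixels depend on $L$, which should be close to the unknown optimum. A search over all powers of two would bring back the spread. The next lemma avoids this.

**Lemma 4.3.** *With $n^{O(1)}$ operations, one can compute a set $\mathcal L$ of $n^{O(1)}$ positive numbers, one of which satisfies $\mathrm{OPT}\le L\le2\,\mathrm{OPT}$.*

*Proof.* Consider the breakpoints for $L=\mathrm{OPT}$ and $\kappa=\frac14$, for which $\Gamma=2^{n+3}K$. We compare the point $s$ with the point $2s$ of the slice $x_0=2$.

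Suppose that $h(s)$ and $h(2s)$ lie in the same bucket for every $h\in\mathcal H$. Lemma 4.1 then turns an optimal reduced path into a path from $2s$ to $2t$ in the slice $x_0=2$, of cost at most $\frac32\mathrm{OPT}$. Scaling by $\frac12$ gives a path from $s$ to $t$ of cost at most $\frac34\mathrm{OPT}$, a contradiction.

So for some $h\in\mathcal H$ with $h(s)\ne0$, the interval $[\,|h(s)|,\,2|h(s)|\,]$ contains a breakpoint. Since $(1+\delta)^I\le2\Gamma$, there are a positive weight $w$ and a word $\alpha$ such that $w\,\Theta_\alpha|h(s)|$ is within a factor $4\Gamma$ of $\mathrm{OPT}$. We can therefore take for $\mathcal L$ all positive numbers of the form
$$2^j\,w\,\Theta_\alpha\,|h(s)|,$$
where $j$ is an integer with $|j|\le n+6+\lceil\log_2K\rceil$, $w$ is a weight, $\alpha$ is a word, and $h\in\mathcal H$. ∎

### 4.5 The algorithm and its running time

Let $\varepsilon\in(0,\frac12]$, let $M$ be as in Theorem 4.2, and fix $L\in\mathcal L$. We construct the pixels for this $L$ and for
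$$\kappa:=\frac{\varepsilon}{16M^2},\qquad\text{and we put}\qquad\eta:=4\kappa L=\frac{\varepsilon L}{4M^2}.$$
We keep only the pixels that lie in a cell. In each such pixel $A$ we choose a sample point $p_A$, the average of the vertices of its closure.

For $x\in C_i$ and a pixel $B\subseteq C_i$, let $c_i(x,B)$ be $w_i\operatorname{dist}(x,B)$, rounded up to a multiple of $\eta$. We fill a table as follows. We set $T_0(\{t\}):=0$, and $T_0(A):=3L$ for all other pixels. For $k=1,\dots,M$, we set
$$R_k(x):=\min\Bigl\{3L,\ \min_{i,B}\bigl(c_i(x,B)+T_{k-1}(B)\bigr)\Bigr\},\qquad T_k(A):=R_k(p_A),$$
where the inner minimum ranges over all $i$ and $B$ with $x\in C_i$ and $B\subseteq C_i$.

Let $D_k(x)$ be the minimum of $3L$ and the least cost of a path from $x$ to $t$ with at most $k$ links. The cells are compact, so $D_k$ is lower semicontinuous.

**Lemma 4.4.** *For $0\le k\le M$ and every point $x$ of a pixel $A$, we have $|T_k(A)-D_k(x)|\le2k\eta$. For $k\ge1$, we also have $|R_k(x)-D_k(x)|\le(2k-1)\eta$.*

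*Proof.* Let $x,x'$ lie in the same pixel. If $D_k(x)<3L$, then Lemma 4.1 gives $D_k(x')\le D_k(x)+4\kappa L$. If $D_k(x)=3L$, this inequality is trivial. So $D_k$ varies by at most $\eta$ on each pixel.

We use induction on $k$, the case $k=0$ being clear. For $k\ge1$,
$$D_k(x)=\min\Bigl\{3L,\ \inf_{i,\,y:\ x,y\in C_i}\bigl(w_i\|x-y\|+D_{k-1}(y)\bigr)\Bigr\}.$$
We group the points $y$ by their pixels $B$. Replacing $D_{k-1}(y)$ by $T_{k-1}(B)$ changes the value by at most $2(k-1)\eta$, and rounding changes it by at most $\eta$. This proves the bound for $R_k$. Applying that bound at $p_A$, and passing from $p_A$ to $x$, proves the bound for $T_k$. ∎

**Extracting a path.** The sample points of consecutive pixels need not fit together, so we do not connect them. Instead, we set $z_M:=s$ and proceed for $k=M,\dots,1$. If $R_k(z_k)=3L$, we discard this value of $L$. Otherwise, we choose $(i,B)$ attaining $R_k(z_k)$, and let $z_{k-1}$ be the point nearest to $z_k$ in the closure of $B$. The segment $z_kz_{k-1}$ lies in $C_i$. We output it as a link of index $i$ and record its *rounded cost* $\gamma_k:=c_i(z_k,B)$. We also discard $L$ if $z_0\ne t$.

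We run this procedure for every $L\in\mathcal L$ and return the path of least total rounded cost.

**Theorem 4.5.** *Fix $d$. Given $n$ weighted convex polytopes in $\mathbb R^d$, points $s,t$, and $\varepsilon\in(0,1]$, one can compute a path from $s$ to $t$ of cost at most $(1+\varepsilon)\mathrm{OPT}$, or report that no path exists, using*
$$(n/\varepsilon)^{O(1)}$$
*arithmetic operations and comparisons. For rational input, the bit complexity is polynomial in $1/\varepsilon$ and the input length.*

*Proof.* We show that the algorithm above achieves the factor $1+2\varepsilon$ for $\varepsilon\le\frac12$. Halving $\varepsilon$ then gives the statement.

Every run that is not discarded yields a path from $s$ to $t$ whose cost is at most its rounded cost. So it suffices to analyze a run with $\mathrm{OPT}\le L\le2\,\mathrm{OPT}$. By Theorem 4.2, we have $D_M(s)\le(1+\varepsilon)\mathrm{OPT}\le\frac32L$.

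Consider step $k$. By Lemma 4.4, $D_{k-1}\le T_{k-1}(B)+2(k-1)\eta$ on $B$. By lower semicontinuity, this also holds on the closure of $B$. Therefore
$$\gamma_k+D_{k-1}(z_{k-1})\ \le\ R_k(z_k)+2(k-1)\eta\ \le\ D_k(z_k)+(4k-3)\eta .$$
The error terms add up to at most $2M^2\eta=\varepsilon L/2$. So whenever the run reaches $z_k$,
$$\sum_{j>k}\gamma_j+D_k(z_k)\ \le\ (1+\varepsilon)\mathrm{OPT}+\frac{\varepsilon L}{2}\ \le\ \frac74L. \tag{7}$$
For $k\ge1$, this gives $R_k(z_k)\le\frac74L+2M\eta<3L$, so the run continues. For $k=0$, it gives $D_0(z_0)<3L$, which means $z_0=t$. By (7), the total rounded cost is at most $(1+2\varepsilon)\mathrm{OPT}$.

It remains to bound the running time. The quantities $|\mathcal L|$, $M$ and $Z(\kappa)$ are all $(n/\varepsilon)^{O(1)}$. Each value $c_i(x,B)$ requires one nearest-point computation. It matters only if it is below $3L$, so we find it by comparing squares with $3L/\eta=12M^2/\varepsilon$ multiples of $\eta$. No square roots are needed. This proves the bound on the number of operations.

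For rational input, we may assume that $1/\varepsilon$ is an integer. The forms, breakpoints, sample points and table entries then have polynomial bit length. Each $z_{k-1}$ is the image of $z_k$ under an orthogonal projection onto a flat of the arrangement. This is an affine map with rational coefficients of polynomial bit length. Written over a common denominator, the coordinates thus gain only polynomially many bits in each of the $M$ steps. ∎

## 5 Conclusion

We have shown that the weighted region problem has a fully polynomial approximation scheme in every fixed dimension, with a number of operations that depends only on $n$ and $\varepsilon$. A pixel need not have small diameter, as long as paths can be transported inside it. Such pixels need to be refined only at polynomially many scales.

The scheme is not practical. Elimination can square the number of forms in each dimension, and we made no attempt to optimize the exponents. In the plane, the earlier algorithms are faster unless the ratio of the weights is astronomically large. It would be interesting to know the best exponent for $d=3$.

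We do not know whether an exactly optimal path always has polynomially many links when $d\ge3$. Our proof also leaves open the cases of curved cells and of costs that depend on the direction of travel. Lemma 2.1 needs convex cells, and the removal of loops needs a lighter cell to be cheaper in every direction.

## A Proofs for Section 2

### A.1 Proof of Lemma 2.1

We prove the first claim by induction on the number of cells. Parametrize the curve by arc length; a curve of length zero needs no links. If the curve misses the lightest cell $C_1$, we delete that cell. Otherwise, we replace the part between its first and last visits to $C_1$ by a single link of index $1$. This does not increase the cost, because $w_1$ is the least weight.

If the part before the first visit has positive length, it lies in the closed set $C_2\cup\dots\cup C_n$. It meets $C_1$ only at its end, so deleting $C_1$ does not change its cost, and the induction hypothesis applies. The same holds for the part after the last visit.

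For the second claim, suppose that two links of index $i$ have no link of smaller index between them. We replace both, and everything between them, by one link of index $i$. This link lies in $C_i$ by convexity. By the triangle inequality, it costs no more than the links it replaces. The number of links drops, so repeating this ends with a reduced path.

A reduced path has at most one link of index $1$. The parts before and after it are reduced and use at most $n-1$ indices. By induction, there are at most $2^n-1$ links. ∎

### A.2 Proof of Lemma 2.2

We work with affine functions and homogenize at the end. Let $F_d$ be the set of non-constant input forms. For $\ell=d,\dots,1$, we are given a set $F_\ell$ of non-constant affine functions of $x_1,\dots,x_\ell$. Put $Q:=\ell|F_\ell|+1$.

For $f\in F_\ell$ with linear coefficients $a_1,\dots,a_\ell$, let $\pi_f(q):=\sum_i a_iq^{\ell-i}$. Call an integer $q\in[1,Q]$ *bad* for $f$ if
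$$|\pi_f(q)|<\frac{\max_i|a_i|}{\ell\,(Q+1)^{\ell-1}}.$$
The Lagrange basis polynomials for $\ell$ distinct integers in $[1,Q]$ have coefficients of absolute value at most $(Q+1)^{\ell-1}$. If $\ell$ integers were bad for $f$, interpolation would make every $|a_i|$ smaller than $\max_i|a_i|$, which is impossible. Hence some $q\in[1,Q]$ is bad for no function in $F_\ell$, and we find it by trying all values.

We change coordinates by substituting $x_i+q^{\ell-i}x_\ell$ for $x_i$, for all $i<\ell$. The coefficient of $x_\ell$ in $f$ becomes $\pi_f(q)$, and the other coefficients are unchanged. Dividing each $f$ by $\pi_f(q)$ gives the set $\mathcal H_\ell$. Its linear coefficients are at most $\ell(Q+1)^{\ell-1}$ in absolute value. We let $F_{\ell-1}$ be the set of non-constant differences of two members of $\mathcal H_\ell$.

Later substitutions involve only $x_1,\dots,x_{\ell-1}$, so they preserve property 1. Property 2 holds by construction. For property 3, the difference of two distinct members of $\mathcal H_\ell$ is either a non-zero multiple of a member of $\mathcal H_{\ell-1}$, or a non-zero constant, which is a multiple of $x_0$.

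Finally, $|F_{\ell-1}|\le|F_\ell|^2$, so all sets have size $n^{O(1)}$. There are $d$ substitutions, and each of them and its inverse has entries of size $n^{O(1)}$. This gives property 4 and the bound on the number of operations. ∎
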